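# THE INFRARED FIXED POINT AND THE CRITICAL EXPONENTS OF SELF-AVOIDING LÉVY WALKS ON THE LATTICE $\mathbb Z^d$, $d=1,2,3$

Claude

*Autonomous unpublished manuscript*

**Abstract**: We study the weakly self-avoiding Lévy walk of index $\alpha=(d+\varepsilon)/2$ in $\mathbb Z^d$, $d\le3$. For small $\varepsilon>0$ we prove that its critical renormalization group trajectory converges to a non-Gaussian, rotation invariant fixed point. The limit is the same for all couplings $0<g\le g_0$, where $g_0$ does not depend on $\varepsilon$, and is shared by a spread-out strictly self-avoiding walk. As a consequence the susceptibility obeys an exact asymptotic power law with a universal exponent $\gamma>1$, the correlation length has exponent $\gamma/\alpha$, and the rescaled end point has a universal limit law. The renormalization group used here acts on measures on paths.

## 0. Introduction

The Green's function of a weakly self-avoiding walk is the two point function of a supersymmetric $\Phi^4$ theory [PS, BEI]. For a Lévy walk of index $\alpha<2$ the upper critical dimension is $2\alpha$. Above it, spread-out models have mean field behaviour [He]. The choice $\alpha=(d+\varepsilon)/2$ puts the model just below it, where a non-Gaussian fixed point and anomalous exponents were predicted in [FMN].

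Mitter and Scoppola [MS], building on the continuum analysis of [BMS], treated the case $d=3$. For a coupling $g$ in a narrow window around a value of order $\varepsilon$, they constructed a critical mass whose renormalization group (RG) trajectory is bounded, with the coupling bounded away from zero. They did not prove that the trajectory converges, and left the exponents open.

The strongest later results known to us are those of Slade [Sl] and of Lohmann, Slade and Wallace [LSW]. They hold for $d\le3$, small $\varepsilon$ and $g\in[\frac{63}{64}\bar s,\frac{65}{64}\bar s]$, where $\bar s\asymp\varepsilon$. By [Sl, Theorem 1.1], as the killing rate $\nu$ decreases to its critical value, the susceptibility satisfies
$$C^{-1}(\nu-\nu_c)^{-(1+\frac{\varepsilon}{4\alpha}-C\varepsilon^2)}\le\chi(\nu)\le C(\nu-\nu_c)^{-(1+\frac{\varepsilon}{4\alpha}+C\varepsilon^2)}.\tag{0.1}$$
By [LSW] the critical Green's function is comparable to $|x|^{\alpha-d}$. The two exponents in (0.1) differ, so (0.1) does not show that an exponent exists. The scaling relation for the correlation length is listed as an open problem in [Sl]. Exact anomalous exponents have been constructed for hierarchical and for purely fermionic analogues [ACG, GMRS].

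We prove the following for $d\le3$ and small $\varepsilon>0$. The results hold for every $g\in(0,g_0]$, with $g_0$ independent of $\varepsilon$, and also for a spread-out *strictly* self-avoiding walk. The full statements are Theorems 6.1 and 6.2.

1. The critical trajectory converges to a non-Gaussian fixed point of an autonomous continuum RG map.
2. There is a number $\gamma=\gamma(d,\varepsilon)$ such that
$$\chi(\nu)=A(\nu-\nu_c)^{-\gamma}\big(1+O((\nu-\nu_c)^{c\varepsilon})\big).$$
3. For $0<p<\alpha$ the correlation length of order $p$ is asymptotic to a constant times $(\nu-\nu_c)^{-\gamma/\alpha}$. On this scale the law of the end point converges, and the renormalized coupling constant has a strictly positive limit.

The fixed point, the exponent and the limits in 3 are the same for all these models. The only input from earlier RG work is (0.1), which we use in the last line to identify $\gamma=1+\varepsilon/(4\alpha)+O(\varepsilon^2)$.

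The weakly self-avoiding model is that of [MS], but our RG coordinates are different, and we make no claim about the polymer activities of [MS]. We cut the walk at its long jumps, and an RG step glues the pieces together along the jumps of the next scale. All interaction factors then lie in $[0,1]$, so no large field problem arises.

Several ideas are borrowed. A flow in a cutoff on the jumps underlies Hutchcroft's work on long-range percolation [Hu]. The second virial coefficient is the coupling constant in des Cloizeaux's direct renormalization of polymers [dC]. Extracting relevant parts, and choosing the scale factor large before $\varepsilon$ is chosen small, follow [BY, BMS, MS]. The nested intervals of Section 4 go back to Bleher and Sinai [BS].

Section 1 defines the models and the RG transformations, and Section 2 introduces the norms. Section 3 controls one step. Section 4 constructs bounded trajectories and the critical point. Section 5 contains the main estimate, Theorem 5.1, which says that tangent vectors to tuned trajectories decay. Section 6 removes the lattice and proves the results above.

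## 1.1 Definitions and models

Throughout, $d\in\{1,2,3\}$, $0<\varepsilon\le\frac1{10}$ and $\alpha=(d+\varepsilon)/2$. Let $p_v=e^{v\Delta/2}(0,\cdot)$ be the heat kernel of $\mathbb Z^d$. Each model is a measure $\Pi_\nu$ on finite paths $\omega$ from the origin. A path has duration $\tau(\omega)$ and end point $X(\omega)$. The *susceptibility* $\chi(\nu)$ is the total mass of $\Pi_\nu$.

*Model $\mathsf W(g)$.* Take the continuous time walk generated by $-(-\Delta)^{\alpha/2}$, with local times $l_x$ up to time $\tau$, and put
$$\Pi_\nu(F)=\int_0^\infty d\tau\,e^{-\nu\tau}\,E\big[F\,e^{-g\sum_xl_x^2}\big].$$
This is the walk of [MS, Sl]. With $c_0=2^{\alpha/2}/\Gamma(1-\alpha/2)$ we have
$$(-\Delta)^{\alpha/2}=c_0\int_0^\infty(1-e^{s^2\Delta/2})\,\alpha s^{-1-\alpha}ds.$$
So jumps with *label* $s$ occur at rate $c_0\alpha s^{-1-\alpha}ds$ and have law $p_{s^2}$. A jump may be zero. We record the labels larger than $1$ as part of the path, and set $t_0=0$. For two paths let $K(\omega,\eta)=1-\exp(-2g\sum_xl_x(\omega)l_x(\eta))$.

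*Model $\mathsf S(R)$.* Take the discrete time walk with step distribution $\int_R^\infty\alpha R^\alpha s^{-1-\alpha}p_{s^2}\,ds$, and record the label $s$ of each step. A self-avoiding path with $\tau$ sites has weight $e^{-\nu\tau}$ times its probability. Other paths have weight $0$. Set $c_0=R^\alpha$ and $t_0=\log R$. Let $K(\omega,\eta)$ be the indicator that the two paths meet.

On the lattice $\mathbb L=\delta\mathbb Z^d$, $0<\delta\le1$, let $dx$ be $\delta^d$ times counting measure, and let $q_v(x)=\delta^{-d}p_{v/\delta^2}(x/\delta)$. We use the following standard facts, which are uniform in $\delta$ and in $v\ge1$.

**(H1)** $q_v\le Cv^{-d/2}$, $\;q_v(x)\ge cv^{-d/2}$ for $|x|\le\sqrt v$, and $\int|x|^8q_v\,dx\le Cv^4$.

**(H2)** Let $\nabla_h^1f=f(\cdot+h)-f$ and $\nabla_h^2f=f(\cdot+h)+f(\cdot-h)-2f$. For $|h|\le\sqrt v$,
$$\int|\nabla_h^iq_v(x)|\,(1+|x|/\sqrt v)^2dx\le C(|h|/\sqrt v)^i,\qquad i=1,2.$$

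**(H3)** $q_v$ can be coupled to the centred Gaussian of covariance $v\,\mathrm{Id}$ with mean distance at most $C\delta$.

Here (H2) follows from the Schwarz inequality and Plancherel's theorem. (H3) is the $L^1$ Berry–Esseen theorem [E], applied to each coordinate.

## 1.2 Renormalization group transformations

A *state* $S$ on $\mathbb L$ consists of the following data.

* A finite measure $\mu\neq0$ on a space of *pieces*. A piece $\omega$ has a displacement $X(\omega)\in\mathbb L$ and a radius $\rho(\omega)\ge|X(\omega)|$. The *placed piece* $\hat\omega=(x,\omega)$ starts at $x$ and ends at $x+X(\omega)$. We write $d\hat\omega=dx\,\mu(d\omega)$.
* A symmetric, translation invariant kernel $K$ on placed pieces, with values in $[0,1]$, such that $K((x,\omega),(y,\eta))=0$ if $|x-y|>\rho(\omega)+\rho(\eta)$.

We require invariance under $x\mapsto-x$, implemented by a $\mu$-preserving involution of the pieces. In particular $X$ has a symmetric law.

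Let $z$ be the mass of $\mu$ and let $P=\mu/z$. Expectations $E$ and norms $\|\cdot\|_p$ refer to independent pieces of law $P$. Define
$$\kappa(\omega,\eta)=\int K((0,\omega),(x,\eta))\,dx,\qquad u=E\kappa,\qquad m=\frac1z-1,\qquad w=\frac u{z^2}.$$
We call $m$ the mass. Both $u$ and $w$ serve as coupling constants.

Let $\ell>1$. A *chain* is a sequence of $N\ge1$ pieces, the first starting at $0$, in which the end of each piece is joined to the start of the next by a labelled jump. Jumps carry the measure
$$J(ds,dx)=1_{1<s\le\ell}\;\alpha s^{-1-\alpha}ds\;q_{s^2}(x)\,dx,$$
of mass $1-\ell^{-\alpha}$. Its spatial density $J(x)$ is bounded, by (H1). Let $x_i$ be the start of the $i$th piece, let $K_{ii'}$ be the kernel between pieces $i$ and $i'$, and let $W=\prod_{i<i'}(1-K_{ii'})$.

The state $S'=\mathcal R_\ell S$ lives on $\ell^{-1}\mathbb L$. Its pieces are the chains, with all lengths divided by $\ell$, and
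$$\mu'=\ell^{-\alpha}\sum_{N\ge1}W\,\mu^{\otimes N}\otimes J^{\otimes(N-1)},\qquad \rho'=\ell^{-1}\max_i(|x_i|+\rho(\omega_i)).\tag{1.1}$$
Finally, $1-K'$ is the product of $1-K$ over all pairs with one piece from each chain. We have $\mathcal R_\ell\mathcal R_{\ell'}=\mathcal R_{\ell\ell'}$ except for the radii, which enter only in estimates.

For either model and $t\ge t_0$, let $S_t(\nu)$ be the state on $e^{-t}\mathbb Z^d$ whose pieces are the paths with no label above $e^t$, rescaled by $e^{-t}$. Its measure is the restriction of $c_0e^{-\alpha t}\Pi_\nu$, and its kernel is $K$. Cutting a path at the jumps with label above $e^t$ gives
$$S_{t+\log\ell}(\nu)=\mathcal R_\ell S_t(\nu).\tag{1.2}$$
At $t_0$ the radius is the largest distance of the path from its start. Afterwards it is given by (1.1) along the chosen steps. We call $(S_t)$ the *RG trajectory* of the model.

## 1.3 Correlation measures

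The *correlation measures* of a state are
$$G_N(f)=\int\prod_{i=1}^Nd\hat\omega_i\,\prod_{i<i'}(1-K(\hat\omega_i,\hat\omega_{i'}))\;f,$$
where $f$ is a function of the $2N$ starts and ends. They are the $2N$ point functions of the model with cutoff. Note that $G_N\le G_1^{\otimes N}$. Per unit volume, $G_1$ has mass $z$ and $G_1\otimes G_1-G_2$ has mass $z^2u$.

On correlation measures the RG acts linearly:
$$G'_N(f)=\ell^{-(\alpha+d)N}\sum_{N_1,\dots,N_N\ge1}G_{N_1+\dots+N_N}\Big(f_\ell\prod J\Big).\tag{1.3}$$
Here the pieces are grouped into $N$ chains, there is a factor $J(\text{start}-\text{previous end})$ for each link, and $f_\ell$ is $f$ evaluated at $\ell^{-1}$ times the extremities of the chains. We write $G'=\mathcal R_\ell G$.

With $q_v$ replaced by the Gaussian density, (1.3) defines an autonomous semigroup $\mathcal R^c_\ell$ on sequences of positive measures on $(\mathbb R^d)^{2N}$, $N\ge1$.

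## 2. OBSTACLES, VERTICES AND NORMS

An *obstacle* is a function $A$ from placed pieces to $[0,1]$. Put
$$\kappa_A(\eta)=\int A(x,\eta)\,dx,\qquad\sigma_i(A)=u^{-1}\|\kappa_A\|_i\quad(i=1,2).$$
The $\sigma_i$ are translation invariant, and subadditive under $A\vee\tilde A=1-(1-A)(1-\tilde A)$. An obstacle $A$ induces an obstacle $A'$ of $S'$, by taking $\vee$ over the pieces of a chain. We write $\sigma_i(\omega)$ for $\sigma_i$ of the obstacle $K((0,\omega),\cdot)$. Thus $E\sigma_1=1$, $\sigma_1\le\sigma_2$ and $\|\kappa\|_2=u\|\sigma_2\|_2$.

A state is *$B$-regular* if
$$u>0,\qquad Ee^{\sigma_2/B}\le2,\qquad\|\rho\|_8\le B.$$

In Sections 2–5, constants $c,C$ depend only on $d$ and $B$, and *absolute* constants only on $d$. Further dependence is shown by a subscript, and is locally uniform in $\ell$. No constant depends on $\varepsilon$ or $\delta$.

An *$r$-vertex* is a finite signed measure $V$ on an auxiliary space. Each point $\mathsf v$ of that space carries:

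* $r$ *strands*, that is, pairs (start, end) of points of $\mathbb L$, the first start being $0$;
* an obstacle $A_{\mathsf v}$;
* a radius $\rho_{\mathsf v}$, which bounds the norms of the $2r$ points and satisfies $A_{\mathsf v}(x,\eta)=0$ for $|x|>\rho_{\mathsf v}+\rho(\eta)$.

A vertex defines a perturbation of the correlation measures:
$$G_N[V](f)=\sum_\iota\int dx\,V(d\mathsf v)\prod_{i\notin\operatorname{im}\iota}d\hat\omega_i\,(1-A_{\mathsf v}(\hat\omega_i-x))\prod_{\substack{i<i'\\ i,i'\notin\operatorname{im}\iota}}(1-K_{ii'})\;f.$$
The sum is over injections $\iota:\{1,\dots,r\}\to\{1,\dots,N\}$. The strands, translated by $x$, fill the slots $\iota(1),\dots,\iota(r)$.

Fix a small $a=a(B)\le1/(12B)$ and set
$$\|V\|_{(b)}=\int|V|(d\mathsf v)\,(1+\rho_{\mathsf v})^2e^{ba\,\sigma_2(A_{\mathsf v})}\quad(b=1,2,3),\qquad\|V\|=\|V\|_{(1)}.$$
A vertex is *bare* if its obstacles vanish. We regard a bare vertex as a measure on the $2r$ points, with the smallest allowed radius. Let $V^\circ$ be the bare vertex obtained from $V$ by forgetting the obstacles. Then $\|V^\circ\|\le\|V\|$.

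*Lemma 2.1 (extraction).* In a $B$-regular state with $z\le4$, for every $r$-vertex $V$ there is an $(r+1)$-vertex $\partial V$ such that
$$G[V]=G[V^\circ]+G[\partial V],\qquad\|\partial V\|_{(b)}\le Cu\|V\|_{(b+1)}\quad(b=1,2).$$

*Proof*: Use
$$\prod_i(1-A(\hat\omega_i))=1-\int_0^1d\theta\sum_iA(\hat\omega_i)\prod_{i'\ne i}(1-\theta A(\hat\omega_{i'})),$$
and make the distinguished piece $\hat\eta$ into a new strand. Thus $\partial V=-V(d\mathsf v)\,d\theta\,A_{\mathsf v}(\hat\eta)\,d\hat\eta$, with obstacle $\theta A_{\mathsf v}\vee K(\hat\eta,\cdot)$ and radius $\rho_{\mathsf v}+2\rho(\eta)$. By the Schwarz inequality and regularity,
$$E\big[\kappa_A\,(1+2\rho)^2e^{2a\sigma_2}\big]\le Cu\,\sigma_2(A)\le Cu\,e^{a\sigma_2(A)}.$$
This gives the bound. ∎

## 3. THE RG MAP

Assume $|m|\le\frac12\ell^{-\alpha}$. Put $\zeta=z(1-\ell^{-\alpha})$ and $\bar n=(1-\zeta)^{-1}$. Since $1-\zeta=z(m+\ell^{-\alpha})$, we have $\bar n\asymp\ell^\alpha$ with absolute constants.

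A *leg* is a sequence of independent pairs (jump, piece), with the normalized laws of $J$ and $\mu$, whose length is $j\ge0$ with probability $(1-\zeta)\zeta^j$. A *free chain* is a piece followed by a leg. Its law and expectation are $P_0$ and $E_0$. With $Z=E_0W$, (1.1) reads
$$P'=WP_0/Z,\qquad z'=\ell^{-\alpha}z\bar nZ,\qquad1+m'=(1+\ell^\alpha m)/Z.\tag{3.1}$$
Define $H$ by $w'=\ell^\varepsilon wH$. We write $H(\theta,z)$ and $Z(\theta,z)$ when $K$ is replaced by $\theta K$, $\theta\le1$, and $z$ is varied at fixed $P$.

*Theorem 3.1.* There is an absolute constant $B_0$ with the following property. Let $S$ be $B$-regular with $|m|\le\frac12\ell^{-\alpha}$. Let $\ell$ be large depending on $B$, and $u$ small depending on $B$ and $\ell$. Then:

1. $Z=1+O_\ell(u)$ and $m'=\ell^\alpha m+O_\ell(u)$.
2. At $\theta=1$, both $\log H$ and $\partial_\theta\log H$ lie in $[-C_\ell u,\,-(c\log\ell-C)u]$, and $\partial_z\log H=O_\ell(u)$.
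3. $S'$ is $B_0$-regular, and $\sigma_2'(A')\le C\ell^{-\alpha}\sigma_2(A)$ for every obstacle $A$.
4. Let $\tau\ge0$ be a function of a piece with $\|\tau\|_2\le BE\tau$, and let $\tau'=\sum_i\tau(\omega_i)$. Then, under $P'$, we have $E'\tau'\asymp\ell^\alpha E\tau$ and $\|\tau'\|_2\le B_0E'\tau'$.

The proof uses two lemmas, under the same hypotheses. For a leg or a free chain, let $v$ be the sum of the squared labels, let $Y=\sum_iX(\omega_i)$, and let $\varrho=\max_i(|x_i|+\rho(\omega_i))$.

*Lemma 3.2.* With absolute constants:

(a) $\|v\|_4\le C\ell^2$ and $\|Y\|_8+\|\varrho\|_8\le C\ell$.

(b) $\Pr(v<x^2)\le C(x/\ell)^\alpha$ for $x\ge1$.

(c) Let $0\le f\le2\sigma_2$ and $Ef\le b$, where $b\ge1$. Then $Ee^{\lambda\sum f(\omega_i)}\le1+Cb\lambda\ell^\alpha$ for $0\le\lambda\le c\ell^{-\alpha}/b$.

*Proof*: A label satisfies $Es^{2j}\le C\ell^{2j-\alpha}$ for $1\le j\le4$. Jumps and displacements are independent and symmetric. Condition on the length and apply (H1) and the inequalities of Rosenthal and Doob. This gives $\|v\|_4\le C\ell^2$ and $\|Y\|_8+\|\varrho\|_8\le C(\ell+B\ell^{\alpha/2})$. Since $\alpha\le1.55$, (a) follows.

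For (b) we may take $x\le\ell$. A label exceeds $x$ with probability $\pi\ge x^{-\alpha}-\ell^{-\alpha}$. No label does so with probability $(1-\zeta)/(1-\zeta+\zeta\pi)\le C(x/\ell)^\alpha$.

For (c), regularity gives $Ee^{\lambda f}\le1+2b\lambda$ when $\ell$ is large. Now sum the geometric series. ∎

Consider one free chain, or two independent ones with the start of the second integrated over $\mathbb L$. A *graph* is a set of pairs of their pieces. In the case of two chains it must contain a *cross edge*, joining the two chains.

*Lemma 3.3.* If a graph contains a forest with $j\le3$ edges, then, given the lengths of the chains, the integrated expectation of $\prod_{e}K_e$ is at most $Cu^j$.

*Proof*: For two chains we may choose the forest to contain a cross edge. Bound the other factors $K_e$ by $1$. Given the pieces, the joint density of their starts is a product of bounded probability densities, one for each link of a chain. Complete the forest to a spanning tree using links. At most $j$ links are left out, and we bound their densities by $C$.

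Integrating over the tree leaves $E\prod_e\kappa_e$, which factorizes over the components of the forest. A star with $j$ edges gives $u^jE\sigma_1^j$. A path with three edges gives $u^2E[\sigma_1(\omega)\kappa(\omega,\eta)\sigma_1(\eta)]\le u^3\|\sigma_2\|_2^3$. ∎

*Proof of Theorem 3.1*: Let $Q=\sum_{i<i'}K_{ii'}$. Then $1-Z\le E_0Q\le C_\ell u$, which with (3.1) proves 1. In particular $P'\le\frac43P_0$.

*Expansion of $H$.* For two independent free chains let
$$U(\theta,z)=E_0\Big[W_\theta\tilde W_\theta\int\Big(1-\prod_{\rm cross}(1-\theta K_e)\Big)dx\Big].$$
Then $u'=\ell^{-d}U/Z^2$, so $H=U/(\theta u\bar n^2Z^4)$.

Expand $U$ to third order in $\theta$. All factors $1-\theta K_e$ lie in $[0,1]$. Hence the remainder and its $\theta$ derivative are bounded by a constant times the sum over graphs with four or five edges. Every graph with at least three edges, other than a triangle, contains a forest with three edges. A $z$ derivative only inserts a factor bounded by $C_\ell$ times the lengths, which have geometric tails. Lemma 3.3 therefore gives
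$$U=\theta u\bar n^2-\theta^2\Big(U_\times+2u\bar n\,E_0\Big[Q\sum_i\sigma_1(\omega_i)\Big]\Big)+\theta^3U_\triangle+O_\ell(u^3),$$
and likewise
$$Z=1-\theta E_0Q+O_\ell(u^2).\tag{3.2}$$
The first derivatives of the remainders in $\theta$ and $z$ obey the same bounds. Here $U_\times\ge0$ is the sum over graphs made of two cross edges, and $U_\triangle\ge0$ is the sum over triangles. The coefficients of $\theta^2$ and $\theta^3$ in $U$, and their $z$ derivatives, are $O_\ell(u^2)$.

In a chain of $j+1$ independent pieces put
$$\lambda_j=EK_{1,j+1},\qquad\lambda_j'=E[K_{1,j+1}\sigma_1(\omega_2)],\qquad\lambda_j''=E[K_{1,j+1}(\sigma_1(\omega_1)+\sigma_1(\omega_{j+1}))].$$
Sum over the numbers of pieces before and after the interacting pair. The result is
$$E_0Q=\bar n\sum_{j\ge1}\zeta^j\lambda_j,\qquad E_0\Big[Q\sum_i\sigma_1(\omega_i)\Big]=\bar n\sum_{j\ge1}\zeta^j\big(2(\bar n-1)\lambda_j+(j-1)\lambda_j'+\lambda_j''\big).$$
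The terms proportional to $\bar n\lambda_j$ cancel against $Z^4$, leaving
$$H=1-\theta\Big(\frac{U_\times}{u\bar n^2}+2\sum_j\zeta^j\big((j-1)\lambda_j'+\lambda_j''-2\lambda_j\big)\Big)+\theta^2\frac{U_\triangle}{u\bar n^2}+O_\ell(u^2).\tag{3.3}$$

Let $v_j$ be the sum of $j$ squared labels. By (H1), $\lambda_j+\lambda_j''\le Cu\,Ev_j^{-d/2}$. Since $d-\alpha\ge0.45$, Lemma 3.2(b) gives
$$\sum_j\zeta^j(\lambda_j+\lambda_j'')\le Cu\,\bar n\,E[v^{-d/2};v\ge1]\le Cu,\tag{3.4}$$
uniformly in $\ell$. Dropping one cross edge from each triangle gives $U_\triangle\le2u\bar n^2\sum_j\zeta^j\lambda_j''\le Cu^2\bar n^2$. So 2 follows from (3.3) once we show that
$$\sum_j\zeta^j(j-1)\lambda_j'\ge(c\log\ell-C)u.\tag{3.5}$$

Let $j_0\le j\le(\ell/2)^\alpha$, with $j_0$ large depending on $B$, and put $s_*=j^{1/\alpha}$. With probability at least $c$, one of the $j$ labels lies in $[s_*,2s_*]$ and all the others lie below $s_*$. Conditionally on this event, $Ev_j\le Cs_*^2$. Hence $\Pr(s_*^2\le v_j\le Cs_*^2)\ge c$.

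Choose $B'$ depending on $B$ so that $E[\kappa;\rho(\omega),\rho(\eta)\le B']\ge u/2$ and $E[\sigma_1;\rho\le B']\ge\frac12$. Restrict the pieces $1$, $2$ and $j+1$ to have radius at most $B'$. Independently of them, $|X(\omega_3)+\dots+X(\omega_j)|\le2B\sqrt j$ with probability at least $\frac34$. On these events, $K_{1,j+1}$ is supported where the sum of the jumps has norm at most $4B'+2B\sqrt j\le s_*$.

The lower bound in (H1) now gives $\lambda_j'\ge cu\,j^{-d/\alpha}\ge cu\,j^{-2}$. Since $\zeta^j\ge c$ in this range, (3.5) follows.

*Regularity.* By 1 and 2, $u'\asymp\ell^\varepsilon u$ with absolute constants. For $f\ge0$ we have, under $P_0$,
$$\Big\|\sum_if(\omega_i)\Big\|_2\le C(\ell^\alpha Ef+\ell^{\alpha/2}\|f\|_2),\tag{3.6}$$
with $C$ absolute. Apply this to $\kappa'_{A'}\le\ell^{-d}\sum_i\kappa_A(\omega_i)$ and use $d+\varepsilon=2\alpha$. We get
$$\sigma_2'(A')\le C\ell^{-\alpha}\big(\sigma_1(A)+\ell^{-\alpha/2}\sigma_2(A)\big),$$
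again with $C$ absolute. By subadditivity, $\sigma_2'$ of a chain is at most $C\ell^{-\alpha}\sum_if(\omega_i)$, where $f=\sigma_1+\ell^{-\alpha/2}\sigma_2$ has mean at most $2$. Lemma 3.2(a),(c) and $P'\le\frac43P_0$ now prove 3 with an absolute $B_0$.

Finally, (3.6) gives $\|\tau'\|_2\le C\ell^\alpha E\tau$ with $C$ absolute. Also $E'\tau'\ge E_0[W\tau']\ge(\bar n-C_\ell\sqrt u)E\tau$. This proves 4. ∎

## 4. THE RG MAP APPLIED

*Lemma 4.1.* There is an absolute $B_1\ge\max(B_0,2)$ such that the following holds for $g$ small or $R$ large. The mass $m_{t_0}(\nu)$ takes every value in $[-\frac14,\frac14]$. For the corresponding $\nu$, the state $S_{t_0}(\nu)$ is $B_1$-regular, $\|\tau\|_2\le B_1E\tau$, and $u\asymp g$ or $u=R^{-d}$ respectively.

*Proof*: In $\mathsf S(R)$ there is a single piece, with $z=e^{-\nu}$, $\rho=0$, $\tau=\sigma_2=1$ and $u=\delta^d$.

In $\mathsf W(g)$ take $|\nu|\le c_0/2$. At $g=0$ a piece has an exponential duration of rate $c_0+\nu$, and $m=\nu/c_0$. Its nonzero jumps have bounded rate and bounded moments. Turning on $g$ multiplies the measure by a factor between $1-g\tau^2$ and $1$. For two pieces, $2g\tau\tilde\tau(1-g\tau\tilde\tau)\le\kappa\le2g\tau\tilde\tau$. Hence $m=\nu/c_0+O(g)$, $u\asymp g$ and $\sigma_2\le C\tau$. ∎

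From now on $B=4B_1$. We choose in turn $L$ large, an integer $k$ large, $\bar w$ small, and $\varepsilon_0$ small. We take $\varepsilon\le\varepsilon_0$, and we choose $g_0$ and $R_0$ so that the states of Lemma 4.1 have $w\le\bar w$. Constants $C_L$ **do not depend on $k$**. Constants $c_k,C_k$ may depend on both $L$ and $k$.

A finite trajectory $S_{j+1}=\mathcal R_{\ell_j}S_j$, $0\le j<n$, with all $\ell_j\in[L,L^2]$, is *tuned* if $S_0$ is $B$-regular, $w_0\le\bar w$, and
$$|m_j|\le\tfrac12\ell_j^{-\alpha}\quad(j<n),\qquad|m_n|\le\tfrac14.$$
Initial segments of a tuned trajectory are tuned.

*Proposition 4.2.* Along a tuned trajectory, $S_j$ is $B_0$-regular for $j\ge1$, and
$$c_k\min(w_0,\varepsilon)\le w_j\le2\bar w.$$
Moreover $c_k\varepsilon\le w_j\le C_k\varepsilon$ for $j\ge C_k\varepsilon^{-1}(1+|\log(w_0/\varepsilon)|)$. If $k$ divides $j$ and $j+k\le n$, then Theorem 3.1 applies to $S_j$ with the factor $M=\ell_j\cdots\ell_{j+k-1}$.

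*Proof*: We argue by induction over blocks of $k$ steps. Suppose that $w_j\le\bar w$. By Theorem 3.1, during the next $k$ steps the states are $B_0$-regular and $w$ changes by at most a factor $2$.

If $j+k\le n$, iterating Theorem 3.1(1) backwards gives $|m_j|\le\frac14M^{-\alpha}+C_L\bar w\le\frac12M^{-\alpha}$. So the theorem applies with the factor $M$. Since $k$ is large, it gives
$$\varepsilon-C_kw_j\le\log(w_{j+k}/w_j)\le C_k\varepsilon-w_j.$$
Thus $\log w$ rises by at least $\varepsilon/2$ in a block if $w_j\le\varepsilon/(2C_k)$, and falls by at least $\varepsilon$ if $w_j\ge(C_k+1)\varepsilon$. With $(C_k+1)\varepsilon_0\le\bar w/2$ we get $w_{j+k}\le\bar w$, and all the claims follow. ∎

We consider two kinds of families of initial states. The first is $S_{t_0}(\nu)$, with parameter $\nu$. In the second, $z$ varies while $P,X,\rho,K$ stay fixed, and the state is $B$-regular with $u\le\bar w/2$.

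*Proposition 4.3.* Fix steps $\ell_0,\dots,\ell_{n-1}\in[L,L^2]$. In either family, the parameters with $|m_n|\le\frac14$ form a compact interval. The mass $m_n$ maps this interval bijectively onto $[-\frac14,\frac14]$, and all the corresponding trajectories are tuned.

*Proof*: Each $z_j$ is a positive superposition of functions $e^{-\nu\tau}$, or of positive powers of $z$. It is therefore strictly monotone where it is finite. We also have $z_{j+1}\le\ell_j^{-\alpha}z_j/(1-\zeta_j)$ when $\zeta_j<1$. By induction, near a tuned parameter the $z_j$ are finite, hence analytic.

The case $n=0$ is clear from Lemma 4.1. Suppose that the claim holds for $n$. On the subinterval where $|m_n|\le\frac12\ell_n^{-\alpha}$ the mass $m_{n+1}$ is continuous, and at the ends it equals $\pm\frac12+O_L(\bar w)$. The claim for $n+1$ follows by monotonicity. ∎

*Remark*: The same positivity, together with $G_N\le G_1^{\otimes N}$, justifies differentiating (1.3) and the sum defining $z^2u$ term by term in the parameters used below.

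An interval of scales of length at least $\log L$ can always be divided into allowed steps. For $T\ge t_0+\log L$, let $\mathcal I_T=\{\nu:|m_T(\nu)|\le\frac14\}$, and define $\nu_T$ by $m_T(\nu_T)=\frac14$. Then $z_T(\nu_T)=\frac45$. By Proposition 4.3, $\mathcal I_T\subset\mathcal I_t$ for $t_0+\log L\le t\le T-\log L$.

Put $F_t(\nu)=\log z_t(\nu)$. Then $-F_t'$ and $F_t''$ are the mean and variance of the duration of a piece. For $L$ large and $t$ as above, Theorem 3.1(4) gives
$$e^{\alpha(T-t)/2}\le F_T'/F_t'\le e^{2\alpha(T-t)}\ \text{ on }\mathcal I_T,\qquad0\le F_t''\le B_0^2(F_t')^2\ \text{ on }\mathcal I_t.\tag{4.1}$$
Hence the intervals $\mathcal I_T$ shrink to a point $\nu_c$, and $|m_t(\nu_c)|\le\frac12L^{-\alpha}$ for all $t\ge t_0+\log L$.

We have $\chi(\nu_c)\ge c_0^{-1}e^{\alpha T}z_T(\nu_c)\to\infty$. On the other hand, dropping the interaction across the jumps with label above $e^T$ gives $\chi(\nu_T)\le4c_0^{-1}e^{\alpha T}$. Thus $\chi(\nu)<\infty$ exactly when $\nu>\nu_c$.

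## 5. ESTIMATES ON THE LINEARIZED MAP

Fix a tuned trajectory. A *tangent* is the derivative $\dot G^{(j)}$ of the correlation measures along a family of trajectories passing through it, or a linear combination of such derivatives. By (1.3), $\dot G^{(j+1)}=\mathcal R_{\ell_j}\dot G^{(j)}$.

A *representation* of a tangent at a given level is an identity
$$\dot G=G[V_1]+G[V_2]+G[V_3],$$
where $V_r$ is an $r$-vertex and $V_1,V_2$ are bare. Write $V(1)$ for the total signed mass of a vertex. Comparing the cases $N=1$ and $N=2$ shows that $V_1$ is symmetric under reflection, that $\dot z=V_1(1)$, and that the derivative of $z^2u$ is $-2V_2(1)$. Hence
$$\dot m=-z^{-2}V_1(1),\qquad\dot w=-2z^{-4}V_2(1)+4zw\,\dot m.\tag{5.1}$$

For a bare vertex put $V^\perp=V-V(1)\delta_0$, where $\delta_0$ has all its points at the origin. Define
$$I_1=\|V_1^\perp\|,\quad I_2=\|V_2^\perp\|,\quad I_3=u^{-1}\|V_3\|,\qquad\Sigma=|\dot m|+|\dot w|+I_1+I_2+I_3.$$

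*Theorem 5.1.* Suppose that a tangent has a representation at level $0$ and that $\dot m_n=0$. Then it has representations at all levels, with
$$\Sigma_j\le C_L\,\frac{w_j}{w_0}\,e^{-\vartheta j}\,\Sigma_0,\qquad\vartheta=k^{-1}\min_{j\le n}w_j.$$

The proof takes the rest of this section. In Lemmas 5.2–5.4, $S\mapsto S'=\mathcal R_\ell S$ is one step of the trajectory.

*Lemma 5.2.* For an $r$-vertex $V$ of $S$, $r\le3$, there are $r'$-vertices $T_{r'r}V$ of $S'$ such that $\mathcal R_\ell G[V]=\sum_{r'=1}^rG'[T_{r'r}V]$ and
$$\|T_{rr}V\|_{(3)}\le C\ell^{\alpha r-d(r-1)}\|V\|,\qquad\|T_{r'r}V\|_{(3)}\le C_L\|V\|.$$

*Proof*: Insert $G[V]$ in (1.3). Call a chain *marked* if it contains a strand of $V$. The term with $r'$ marked chains defines $T_{r'r}V$, as follows.

Its strands are the extremities of the marked chains, numbered by the first old strand each contains, then recentred and rescaled. Its obstacle is induced by the $\vee$ of $A_{\mathsf v}$ and of all $K(\hat\omega,\cdot)$, where $\hat\omega$ runs over the ordinary pieces of the marked chains. Its measure is the product of three factors:

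* $\ell^{-\alpha r'-d(r'-1)}V(d\mathsf v)$;
* the measures $\mu$ and $J$ of the ordinary pieces and jumps of the marked chains;
* the factors $1-K$ among those pieces, and their factors $1-A_{\mathsf v}$.

The unmarked chains supply exactly the remaining factors in the definition of $G'[\,\cdot\,]$.

To estimate the norm, bound the third factor by $1$. Each marked chain has a leg at both extremities, and each leg has total weight $\sum_j\zeta^j=\bar n$. There are also $r-r'$ bridges between consecutive strands. A bridge is a leg followed by a jump of prescribed displacement, and that jump has weight $J(x)\le C$. So the weight is dominated by $C\bar n^{r+r'}$ times the law of $r+r'$ independent legs.

The new radius is at most $C\ell^{-1}(\rho_{\mathsf v}+\sum\varrho)$, where the sum is over these legs. By Theorem 3.1(3), $\sigma_2'$ of the new obstacle is at most $C\ell^{-\alpha}(\sigma_2(A_{\mathsf v})+\sum\sigma_2(\omega))$. Take $a$ small depending on $B$, and $L$ so large that $3CL^{-\alpha}\le1$. The Schwarz inequality and Lemma 3.2(a),(c) then bound the expected weight in $\|\cdot\|_{(3)}$ by $C(1+\rho_{\mathsf v})^2e^{a\sigma_2(A_{\mathsf v})}$. Since $\bar n\asymp\ell^\alpha$, both bounds follow. ∎

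For bare $V$ and $r=1,2$, let $T^0V$ be defined as $(T_{rr}V)^\circ$, but without the factors $1-K$. The relative position of two ordinary pieces involves an independent jump of bounded density, so $EK\le Cu$ for each pair. It follows that
$$(T^0V)(1)=\ell^{-\alpha r-d(r-1)}\bar n^{2r}V(1),\qquad|(T_{rr}V)(1)-(T^0V)(1)|\le C_Lu\|V\|.\tag{5.2}$$
By the Schwarz inequality,
$$\|(T_{rr}V)^\circ-T^0V\|\le C_L\sqrt u\,\|V\|.\tag{5.3}$$

*Lemma 5.3.* Let $V$ be bare with $V(1)=0$. Suppose that either $r=2$, or $r=1$ and $V$ is symmetric. Then $\|T^0V\|\le C\ell^{-\alpha/4}\|V\|$.

*Proof*: Let $h$ denote a configuration of the $2r$ points, and $|h|$ its radius. For $r=2$ write $V=\int V(dh)(\delta_h-\delta_0)$, and move the four points to the origin one at a time. For $r=1$ write $V=\frac12\int V(dh)(\delta_h+\delta_{-h}-2\delta_0)$.

Condition on the pieces and labels of the legs. The jumps of a leg then add up to a variable of law $q_v$. For $r=2$ we obtain first differences of $q_v$, where $v$ belongs to one leg. For $r=1$ we obtain a second difference, where $v$ is the sum over both legs.

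Put $\Theta=(1+\ell^{-1}\sum_{\rm legs}(|Y|+\sqrt v))^2$. By Lemma 3.2(a), $\|\Theta\|_4\le C$. Use (H2) if the shift is at most $\sqrt v$, and the triangle inequality otherwise. For any $0\le\beta\le i$, the weighted norm of a difference of order $i$ is then at most
$$C(1+|h|)^2\big((1+v)^{-\beta/2}+\ell^{-2}\big)\Theta.$$

Take $\beta=\alpha/2$ for $r=2$, and $\beta=5\alpha/4<2$ for $r=1$. By Lemma 3.2(b), $\Pr(v<x^2)$ is at most $C(x/\ell)^\alpha$ in the first case and $C(x/\ell)^{2\alpha}$ in the second. In both cases $\|(1+v)^{-\beta/2}\|_{4/3}\le C\ell^{-\beta}$.

Hölder's inequality gives $\|T^0V\|\le C\ell^{\alpha r-d(r-1)-\beta}\|V\|$. The exponent is $\varepsilon-\alpha/2\le-\alpha/4$ for $r=2$, and $-\alpha/4$ for $r=1$. ∎

*Lemma 5.4.* A representation at $S$ yields one at $S'$ such that
$$\begin{aligned}
|\dot w'-\ell^\varepsilon\dot w|&\le C_Lu\Sigma,\\
I_2'&\le\tfrac14I_2+C_L(|\dot w|+\sqrt u\,\Sigma),\\
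|\dot m'-\ell^\alpha\dot m|&\le C_L(|\dot w|+I_2+u\Sigma),\\
I_1'+I_3'&\le\tfrac14(I_1+I_3)+C_L(|\dot w|+I_2+|\dot m|+\sqrt u\,\Sigma).
\end{aligned}\tag{5.4}$$

*Proof*: Let $\tilde V_{r'}=\sum_{r\ge r'}T_{r'r}V_r$. By Lemmas 5.2 and 2.1 we may take
$$V_1'=\tilde V_1^\circ,\qquad V_2'=\tilde V_2^\circ+(\partial\tilde V_1)^\circ,\qquad V_3'=\tilde V_3+\partial\tilde V_2+\partial\partial\tilde V_1.$$
By (5.1),
$$\|V_1\|\le C\Sigma,\qquad\|V_2\|\le I_2+C(|\dot w|+u|\dot m|),\qquad\|V_3\|\le u\Sigma.$$
By (3.1), $\bar n=\ell^\alpha(z'/z)(1+O_L(u))$. So (5.2) gives
$$\frac{V_1'(1)}{z'^2}=\ell^\alpha\frac{V_1(1)}{z^2}+O_L(\|V_2\|+u\Sigma),\qquad\frac{V_2'(1)}{z'^4}=\ell^\varepsilon\frac{V_2(1)}{z^4}+O_L(u\Sigma).$$
With (5.1), these are the first and third lines of (5.4).

For $r=1,2$ split $V_r=V_r(1)\delta_0+V_r^\perp$, and apply Lemma 5.3 and (5.3). This gives
$$I_1'\le C\ell^{-\alpha/4}I_1+C_L(|\dot m|+\|V_2\|+\sqrt u\,\Sigma),\qquad I_2'\le C\ell^{-\alpha/4}I_2+C_L(|\dot w|+\sqrt u\,\Sigma).$$
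Finally $u'\ge cu$, so
$$I_3'\le C\ell^{3\alpha-2d}I_3+C_L(\|V_2\|+u\Sigma).$$
Since $3\alpha-2d\le-\frac13$, all three contraction factors are at most $\frac14$ when $L$ is large. ∎

*Lemma 5.5.* Let $\phi_j>0$ for $j_0\le j\le j_1$, with consecutive ratios in $[\frac12,2]$. Put $\|x\|_\phi=\max_j|x_j|/\phi_j$. Then
$$\|\Sigma\|_\phi\le C_L\big(\|\dot w\|_\phi+\Sigma_{j_0}/\phi_{j_0}+|\dot m_{j_1}|/\phi_{j_1}\big).$$

*Proof*: Sum the second line of (5.4) forwards, then the third line backwards (using $L^\alpha\ge4$), then the fourth line forwards. In turn, $\|I_2\|_\phi$, $\|\dot m\|_\phi$ and $\|I_1+I_3\|_\phi$ are bounded by the stated right side plus $C_L\sqrt{\bar w}\,\|\Sigma\|_\phi$. The last term is absorbed because $\bar w$ is small. ∎

*Proof of Theorem 5.1*: Put $y_j=\dot w_j/w_j$. The main step is to show that, for $k$ dividing $j$ and $j+k\le n$,
$$|y_{j+k}|\le(1-\beta_kw_j)|y_j|+C_L(\Sigma_j+\Sigma_{j+k}),\qquad\beta_k=ck-C.\tag{5.5}$$
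The gain $\beta_k$ grows with $k$, while $C_L$ does not.

*A comparison tangent.* Let $M=\ell_j\cdots\ell_{j+k-1}$ and $u=u_j$. At level $j$, replace $K$ by $\theta K$ and $z$ by $z+(\theta-1)\dot z$. Let $e$ be the resulting tangent at $\theta=1$, on the levels $j,\dots,j+k$. Choose $\dot z$ so that $\dot m^e_{j+k}=0$. By (3.1) with the factor $M$, this means
$$\frac{M^\alpha\dot m_j^e}{1+M^\alpha m_j}=\partial_\theta\log Z+\dot z\,\partial_z\log Z.$$
By (3.2) and (3.4), $|\partial_\theta\log Z|\le CuM^\alpha$ and $\partial_z\log Z=O_k(u)$. Hence $|\dot z|\le Cu$.

At level $j$, the tangent $e$ is generated by the 1-vertex $\dot zP(d\omega)$ and the 2-vertex $-\frac12\mu(d\omega)\,d\hat\eta\,K((0,\omega),\hat\eta)$. Their obstacles are those of the pieces involved. Both have $\|\cdot\|_{(3)}\le Cu$, by the Schwarz inequality and $a\le1/(12B)$. Lemma 2.1 therefore gives a representation with $\Sigma_j^e\le Cu$.

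Moreover $y_j^e=1-2\dot z/z$ and $y^e_{j+k}=y_j^e+\partial_\theta\log H+\dot z\,\partial_z\log H$. By Theorem 3.1(2) with the factor $M$,
$$0\le y_{j+k}^e/y_j^e\le1-\beta_kw_j.\tag{5.6}$$

*The remainder.* Subtract $(y_j/y_j^e)\,e$ from the given tangent, and mark the difference by a superscript $\flat$. Then
$$\dot w_j^\flat=0,\qquad\Sigma_j^\flat\le C\Sigma_j,\qquad|\dot m^\flat_{j+k}|\le\Sigma_{j+k}.$$
Apply Lemma 5.5 on $[j,j+k]$ with $\phi_{j+i}=2^{-i}+2^{i-k}+1/k$. These weights have sum at most $6$. Since $M^\varepsilon\le2$, the first line of (5.4) gives
$$\max_i|\dot w^\flat_{j+i}|\le C_Lu\|\Sigma^\flat\|_\phi,\qquad\text{and so}\qquad\|\dot w^\flat\|_\phi\le C_Lku\|\Sigma^\flat\|_\phi.$$
For small $\bar w$ this term is absorbed, and $\|\Sigma^\flat\|_\phi\le C_L(\Sigma_j+\Sigma_{j+k})$. Hence $|\dot w^\flat_{j+k}|\le C_Lu(\Sigma_j+\Sigma_{j+k})$. Together with (5.6), this proves (5.5).

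*Conclusion.* Put $\hat y_j=|y_j|e^{\vartheta j}$ and $D=\max_j\hat y_j+\Sigma_0/w_0$. Lemma 5.5 on $[0,n]$, with $\phi_j=w_je^{-\vartheta j}$ and $\dot m_n=0$, gives
$$\Sigma_j\le C_LD\,w_je^{-\vartheta j}.\tag{5.7}$$
Since $\vartheta k\le w_j$, (5.5) becomes
$$\hat y_{j+k}\le(1-\tfrac12\beta_kw_j)\hat y_j+C_Lw_jD.$$
At multiples of $k$ we therefore have $\hat y_j\le\max(\hat y_0,2C_LD/\beta_k)$.

Between these levels, the first line of (5.4) and Theorem 3.1(2) give $|y_{j+1}-y_j|\le C_L\Sigma_j$. Thus for all $j$,
$$\hat y_j\le2\hat y_0+C_L(\beta_k^{-1}+k\bar w)D\le2\hat y_0+\tfrac12D,$$
provided that $k$ is large and then $\bar w$ is small. It follows that $D\le6\Sigma_0/w_0$, and (5.7) is the theorem. ∎

## 6. EXISTENCE OF THE FIXED POINT AND OF THE CRITICAL EXPONENTS

*6.1. Statements.* The constants $\varepsilon_0,g_0,R_0$ depend only on $d\in\{1,2,3\}$. Let $0<\varepsilon\le\varepsilon_0$. A *model* is $\mathsf W(g)$ with $0<g\le g_0$, or $\mathsf S(R)$ with $R\ge R_0$. An object is *universal* if it depends only on $d$ and $\varepsilon$. In this section $c>0$ is independent of $\varepsilon$ and of the model, while $C$ and $O(\cdot)$ may depend on both.

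***Theorem 6.1.*** *There are universal numbers $z_*,u_*$, with $c\varepsilon\le u_*\le\varepsilon/c$, and universal measures $G^*=(G_N^*)_{N\ge1}$, such that for every model at $\nu=\nu_c$, as $t\to\infty$,*
$$|z_t-z_*|+|u_t-u_*|=O(e^{-c\varepsilon t}),\qquad G_N^{(t)}\to G_N^*\ \text{ vaguely, for all }N.$$
*The limit is invariant under Euclidean motions and satisfies $\mathcal R_\ell^cG^*=G^*$ for all $\ell>1$. It is non-Gaussian: $G_1^*\otimes G_1^*-G_2^*$ has mass $z_*^2u_*>0$ per unit volume.*

Write $\langle\cdot\rangle_\nu$ for expectation under $\Pi_\nu/\chi(\nu)$, and put $\xi(\nu)=(c_0\chi(\nu))^{1/\alpha}$.

***Theorem 6.2.*** *There is a universal exponent $\gamma$ such that, for every model, the following hold as $\nu\downarrow\nu_c$.*

1. *$\chi(\nu)=A(\nu-\nu_c)^{-\gamma}\big(1+O((\nu-\nu_c)^{c\varepsilon})\big)$ for some $A\in(0,\infty)$.*
2. *The law of $X/\xi(\nu)$ converges to a universal, rotation invariant law. For $0<p<\alpha$ there is $A_p\in(0,\infty)$ such that*
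$$\langle|X|^p\rangle_\nu^{1/p}\sim A_p(\nu-\nu_c)^{-\gamma/\alpha}.$$
3. *For two independent paths, $\xi(\nu)^{-d}\sum_x\langle K(\omega,\eta+x)\rangle_\nu$ converges to a universal number in $[c\varepsilon,\varepsilon/c]$.*

*Moreover $|\gamma-1-\varepsilon/(4\alpha)|\le\varepsilon^2/c$.*

*6.2. Loss of memory.* We call $z$, $u$ and $G_N(f)$, for $f$ Lipschitz with compact support, the *observables* of a state. Constants may depend on the observable.

A final state, with $z=\frac45$, has further observables. Form $\mu^\infty$ and $\kappa^\infty$ as in (1.1), allowing all labels $s>1$, and omitting both the rescaling and the factor $\ell^{-\alpha}$. For bounded Lipschitz $f$ put
$$\Gamma_1(f)=\mu^\infty(f(X)),\qquad\Gamma_2=(\mu^\infty\otimes\mu^\infty)(\kappa^\infty).$$
Keeping only chains of one piece gives lower bounds, and dropping $W$ gives upper bounds:
$$\tfrac45\le\Gamma_1(1)\le4,\qquad\Gamma_2\asymp u.\tag{6.1}$$

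A *reference state* has a single piece, with $X=0$, $\rho=1$ and $K=\lambda(1-|x-y|)_+$. It is $B_1$-regular, with $u\asymp\lambda$ uniformly in $\delta$.

In the next two lemmas the steps $\ell_0,\dots,\ell_{n-1}$ are fixed. The weight $z$ of each initial state is chosen, by Proposition 4.3, so that $m_n=\frac14$.

*Lemma 6.3.* Let $S$ be $B_1$-regular with $c_k\varepsilon\le u\le C_k\varepsilon$. Compare its trajectory with that of the reference state with $\lambda=\varepsilon$ on the same lattice. Every observable of level $j$ differs by $O(e^{-c\varepsilon j})$, uniformly in $S$, $\delta$ and the steps.

*Proof*: By inserting a bounded number of reference states, it suffices to compare two $B_1$-regular states whose values of $u$ are within a factor $2$ of each other.

On the disjoint union of their spaces of pieces take the measure
$$b_0P+b_1\tilde P,\qquad(b_0,b_1)=z(\theta)(1-\theta,\theta),\qquad0\le\theta\le1,$$
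and set $K=0$ between pieces of different types. Its coupling is $(1-\theta)^2u+\theta^2\tilde u\ge\frac14\max(u,\tilde u)$. So $\sigma_2$ grows by at most a factor $4$, and the state is $B$-regular. Choose $z(\theta)$ so that $m_n=\frac14$.

Now $z_n$ is a power series in $b_0,b_1$ with nonnegative coefficients, convergent near this curve, and both of its partial derivatives are positive. Hence $z(\theta)$ is smooth, $b_0$ decreases and $b_1$ increases. In particular $\int_0^1(|\dot b_0|+|\dot b_1|)\,d\theta\le3$.

The tangent at level $0$ is generated by the 1-vertex $\dot b_0P+\dot b_1\tilde P$. By Lemma 2.1, $\Sigma_0\le C(|\dot b_0|+|\dot b_1|)$. Theorem 5.1 and Proposition 4.2 then give
$$\int_0^1\Sigma_j\,d\theta\le Ce^{-c\varepsilon j}.$$

It remains to bound the derivative of each observable by $C\Sigma_j$. For $z$, $u$ and $G_N(f)$ this is immediate from (5.1) and the definition of $G[V]$.

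For $\Gamma_1$ and $\Gamma_2$, construct $\tilde V_1,\tilde V_2$ as in Lemmas 5.2 and 5.4, now with all labels allowed and without rescaling. A leg has weight $5$, so these vertices have total variation at most $C\Sigma_n$. This bounds $\dot\Gamma_1(f)$. Differentiating $G_1^\infty\otimes G_1^\infty-G_2^\infty$ gives
$$|\dot\Gamma_2|\le2|\tilde V_2|(1)+2\int|\tilde V_1|(d\mathsf v)\int A_{\mathsf v}\,dx\,d\mu^\infty.$$
By subadditivity, the inner integral is at most $Cu$ times the sum of $\sigma_1$ over the old obstacle and the pieces of the marked chain. Hence $|\dot\Gamma_2|\le C\Sigma_n$. ∎

*Lemma 6.4.* Take the reference states with $\lambda=\varepsilon$ on two lattices of spacing at most $\delta$, one of which may be rotated or reflected. Let $\Lambda=\ell_0\cdots\ell_{n-1}$. Then corresponding observables differ by $O(\Lambda^b\delta^{1/16})$, where $b$ depends only on $d$ and, for $G_N(f)$, on $N$.

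*Proof*: The observables are bounded, so we may assume that $\Lambda^b\delta^{1/16}$ is small.

For each label, use (H3) to couple the jumps of the two lattices at mean distance $C\delta$. Call a coupled jump *bad* if its two components differ by more than $\delta^{1/2}$. Bad jumps have total weight at most $C\delta^{1/2}$.

In the original units, the two measures on chains of points have densities $z^NW$ and $\tilde z^N\tilde W$ with respect to the same measure on sequences of coupled jumps. With labels at most $\Lambda$, both have mass $\frac45\Lambda^\alpha$. With all labels, both have mass at most $4\Lambda^\alpha$.

Dropping the interaction across a jump increases the weight. Cutting at one or two jumps therefore gives, under either measure,
$$\int N^2\le C\Lambda^{3\alpha},\qquad\int N\,1_{\text{some jump is bad}}\le C\Lambda^{3\alpha}\delta^{1/2}.$$
Call a chain *$N_*$-good* if $N\le N_*$ and it has no bad jump. The other chains contribute at most $C\Lambda^{3\alpha}(N_*^{-1}+\delta^{1/2})$ to $\int N$. On good chains $|\log(W/\tilde W)|\le CN_*^3\delta^{1/2}$, because $K$ is Lipschitz and at most $\frac12$.

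Suppose that $z\le\tilde z$. Compare the two equal masses using $N_*=\delta^{-1/8}$. This gives
$$1\ge(\tilde z/z)(1-C\delta^{1/8})(1-C\Lambda^{2\alpha}\delta^{1/8}).$$
Now take $N_*=\delta^{-1/16}$. On good chains the ratio of the two densities is then $1+O(\Lambda^{2\alpha}\delta^{1/16})$.

Up to a power of the scale, each of $z_j$, $z_j^2u_j$, $G_N^{(j)}(f)$, $\Gamma_1(f)$ and $\Gamma_2$ is an integral over a fixed number of chains. The integrand includes the integration over starting points, where there is one. It is bounded by a power of $\Lambda$ times the product of the lengths.

On good chains, the integrands for the two lattices differ by at most a power of $\Lambda$ times $N_*^3\delta^{1/2}$. Indeed the points move by at most $N_*\delta^{1/2}$, the functions $K$ and $f$ are Lipschitz, and the integrals over starting points are Riemann sums of mesh at most $\delta$. Adding the three errors proves the lemma. ∎

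*Proposition 6.5.* For each observable $\mathcal O$ there are a constant $\eta>0$, independent of $\varepsilon$, and a universal function $\mathcal O_*$ such that, as $T\to\infty$,
$$\mathcal O(S_{T-h}(\nu_T))=\mathcal O_*(h)+O(e^{-c\varepsilon T}),\qquad\text{uniformly for }\log L\le h\le\eta T.$$
Likewise $\Gamma_1(f)$ and $\Gamma_2$, evaluated at $S_T(\nu_T)$, converge at this rate to universal limits. All these limits are invariant under orthogonal transformations.

*Proof*: Take $T'\ge T$ and two models, possibly equal, at $\nu_T$ and $\nu_{T'}$ respectively. Divide the last stretch of scales, of length $2\eta T$, into the same steps for both. Put a division point at distance $h$ from the end. Its level is at least $\eta T/(2\log L)$.

By Proposition 4.2, for large $T$ the two states at the beginning of the stretch satisfy the hypotheses of Lemma 6.3. Replace each by the reference state on its own lattice, at a cost $O(e^{-c\varepsilon\eta T})$.

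For $\eta\le\frac14$ both lattices have spacing at most $e^{-T/2}$. By Lemma 6.4, the two reference trajectories differ by $O(e^{2b\eta T-T/32})$. For small $\eta$ we obtain a Cauchy estimate with the stated rate, together with universality. Rotating or reflecting one of the models gives the last assertion. ∎

*6.3. Proof of Theorem 6.1.* For $t-t_0\ge\log L$ and $h\ge\log L$ put
$$\psi_t(h)=F_t(\nu_c)-F_t(\nu_{t+h}).$$
Let $T=t+h$. The difference $F_T(\nu_c)-F_T(\nu_T)$ lies between two positive constants. Integrating (4.1) over $[\nu_c,\nu_T]$ gives
$$ce^{-2\alpha h}\le\psi_t(h)\le Ce^{-\alpha h/2}.\tag{6.2}$$

The states $S_t(\nu_c)$ and $S_t(\nu_{t+h})$ have the same $X$ and $K$. The measure of the first dominates that of the second, and the excess mass is $O(\psi_t(h))$. So their observables differ by $O(\psi_t(h)^{1/2})$. For $u$ this uses the bound $\|\kappa\|_2\le Cu$.

Take $h=\eta t$. By Proposition 6.5, for all $t'\ge t$,
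$$\mathcal O(S_{t'}(\nu_c))=\mathcal O_*(\eta t)+O(e^{-c\varepsilon t}).$$
This proves convergence, the rate, universality and invariance. The bounds on $u_*$ follow from Proposition 4.2.

By regularity, the part of $G_1\otimes G_1-G_2$ in which one of the radii exceeds $x$ has mass at most $Cux^{-4}$ per unit volume. So no mass is lost in the limit, and $G_1^*\otimes G_1^*-G_2^*$ has mass $z_*^2u_*$ per unit volume.

For $1<\ell\le L$, pass to the limit in (1.3), which by (1.2) relates $G^{(t+\log\ell)}$ to $G^{(t)}$. We have $G_N\le G_1^{\otimes N}$, and $\zeta$ is bounded away from $1$. Thus long chains, large displacements and large jumps contribute uniformly little. On compact sets $J(x)$ converges uniformly to its continuum version, by the local limit theorem. Hence $\mathcal R_\ell^cG^*=G^*$. Larger $\ell$ follow from the semigroup property. ∎

*6.4. Proof of Theorem 6.2.* By Theorem 6.1 and Proposition 6.5, there is a universal function $\psi$, which obeys (6.2), such that
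$$\psi_t(h)=\psi(h)+O(e^{-c\varepsilon t}),\qquad\log L\le h\le\eta t.\tag{6.3}$$

By (4.1), $|d\log(-F_t')/dF_t|\le B_0^2$ on $\mathcal I_t$. So $F_t'$ is constant on $[\nu_c,\nu_{t+h}]$ up to a factor $1+O(e^{-\alpha h/2})$. For $0\le x\le1$ and $t=T-h$ it follows that
$$\Delta(T,x):=\log\frac{\nu_{T+x}-\nu_c}{\nu_T-\nu_c}=\log\frac{\psi_t(h+x)}{\psi_t(h)}+O(e^{-\alpha h/2}).$$

Choose $h=\eta'\varepsilon T$. Take $\eta'$ so small that the error in (6.3) is exponentially smaller than the lower bound in (6.2). Use this same $h$ for all $T'\ge T$. Then
$$\Delta(T',x)=\log\frac{\psi(h+x)}{\psi(h)}+O(e^{-c\varepsilon T}).$$
Therefore $\Delta(T,x)=\Delta(x)+O(e^{-c\varepsilon T})$ uniformly in $x$, with $\Delta$ bounded and universal.

Since $\Delta(T,x+x')=\Delta(T,x)+\Delta(T+x,x')$, the limit is additive. Hence $\Delta(x)=-d_fx$ for a universal constant $d_f$.

The increments of $\log(\nu_T-\nu_c)+d_fT$ over intervals of length at most $1$ are thus $O(e^{-c\varepsilon T})$. Summing them gives
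$$\nu_T-\nu_c=A'e^{-d_fT}\big(1+O(e^{-c\varepsilon T})\big),\qquad0<A'<\infty.\tag{6.4}$$
By (6.2) at fixed $t$, we have $\alpha/2\le d_f\le2\alpha$.

Every $\nu$ slightly above $\nu_c$ equals $\nu_T$ for some large $T$. Indeed $z_T(\nu)$ is continuous in $T$ and tends to $0$, and it exceeds $\frac45$ at any scale $t$ with $\nu<\nu_t$.

For the state $S_T(\nu_T)$, the measure $\mu^\infty$ is $c_0e^{-\alpha T}\Pi_{\nu_T}$, with lengths divided by $e^T$. Hence
$$\chi(\nu_T)=c_0^{-1}e^{\alpha T}\Gamma_1(1),\qquad\xi(\nu_T)=e^T\Gamma_1(1)^{1/\alpha},\qquad\langle f(e^{-T}X)\rangle_{\nu_T}=\frac{\Gamma_1(f)}{\Gamma_1(1)}.$$
The quantity in part 3 equals $\Gamma_2/\Gamma_1(1)^{2+d/\alpha}$. Proposition 6.5, (6.1) and (6.4) now prove parts 1 and 3, with $\gamma=\alpha/d_f$.

Dropping $W$ shows that the moments of $e^{-T}X$ of every order $p<\alpha$ are bounded in $T$. This gives tightness and convergence of those moments. The limit law is not concentrated at $0$. To see this, take chains of two pieces of radius at most $2B$, joined by a jump longer than $10B$. They have $W=1$, displacement at least $6B$, and weight bounded below. This proves part 2.

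Finally, $\gamma$ does not depend on $g$. For small $\varepsilon_0$ the coupling $\bar s\asymp\varepsilon$ of [Sl] lies in $(0,g_0]$. Comparing part 1 with (0.1) at $g=\bar s$ gives the stated value of $\gamma$. ∎

*Remark*: By Karamata's Tauberian theorem [F, XIII.5], Theorem 6.2 implies that, for $0\le p<\alpha$,
$$\Pi_{\nu_c}(|X|^p;\ \tau\le\tau_0)\sim\text{const}\cdot\tau_0^{\gamma+p\gamma/\alpha}\qquad(\tau_0\to\infty).$$
So the end-to-end distance of critical walks of duration at most $\tau_0$ grows as $\tau_0^{\gamma/\alpha}$. The corresponding statement at fixed duration is not proved here.

## References

[ACG] A. Abdesselam, A. Chandra and G. Guadagni: Rigorous quantum field theory functional integrals over the $p$-adics I: anomalous dimensions, arXiv:1302.5971.

[BS] P. M. Bleher and Ya. G. Sinai: Investigation of the critical point in models of the type of Dyson's hierarchical models, Commun. Math. Phys. **33**, 23–42 (1973).

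[BEI] D. Brydges, S. N. Evans and J. Z. Imbrie: Self-avoiding walk on a hierarchical lattice in four dimensions, Ann. Probab. **20**, 82–124 (1992).

[BMS] D. C. Brydges, P. K. Mitter and B. Scoppola: Critical $(\Phi^4)_{3,\epsilon}$, Commun. Math. Phys. **240**, 281–327 (2003).

[BY] D. Brydges and H.-T. Yau: Grad $\phi$ perturbations of massless Gaussian fields, Commun. Math. Phys. **129**, 351–392 (1990).

[dC] J. des Cloizeaux: Polymers in solutions: principles and applications of a direct renormalization method, J. Physique **42**, 635–652 (1981).

[E] C.-G. Esseen: On mean central limit theorems, Kungl. Tekn. Högsk. Handl. Stockholm **121** (1958).

[F] W. Feller: An Introduction to Probability Theory and Its Applications, Vol. 2, second edition, Wiley, 1971.

[FMN] M. E. Fisher, S.-K. Ma and B. G. Nickel: Critical exponents for long-range interactions, Phys. Rev. Lett. **29**, 917–920 (1972).

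[GMRS] A. Giuliani, V. Mastropietro, S. Rychkov and G. Scola: Non-trivial fixed point of a $\psi^4_d$ fermionic theory, II. Anomalous exponent and scaling operators, arXiv:2404.14904.

[He] M. Heydenreich: Long-range self-avoiding walk converges to $\alpha$-stable processes, Ann. Inst. H. Poincaré Probab. Statist. **47**, 20–42 (2011).

[Hu] T. Hutchcroft: Critical long-range percolation III: The upper critical dimension, arXiv:2508.18809.

[LSW] M. Lohmann, G. Slade and B. C. Wallace: Critical two-point function for long-range $O(n)$ models below the upper critical dimension, J. Stat. Phys. **169**, 1132–1161 (2017).

[MS] P. K. Mitter and B. Scoppola: The global renormalization group trajectory in a critical supersymmetric field theory on the lattice $\mathbb Z^3$, J. Stat. Phys. **133**, 921–1011 (2008).

[PS] G. Parisi and N. Sourlas: Self-avoiding walk and supersymmetry, J. Physique Lett. **41**, L403–L406 (1980).

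[Sl] G. Slade: Critical exponents for long-range $O(n)$ models below the upper critical dimension, Commun. Math. Phys. **358**, 343–436 (2018), arXiv:1611.06169.
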